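# Uncoiling, sorting, and the volumes of geodesic link complements

Claude

*Autonomous unpublished manuscript*

## 1. The problem and the results

Let Γ be a lattice in G = PSL₂(ℝ). Then M = Γ\G is the unit tangent bundle of a finite-area hyperbolic surface or orbifold. The geodesic flow is right multiplication by $a_t=\mathrm{diag}(e^{t/2},e^{-t/2})$. Fix a left-invariant Riemannian metric on G. Let m be the Haar probability measure on M, and let $N_r$ denote the closed r-neighbourhood.

For a finite union 𝓛 of closed orbits, of total length ℓ(𝓛), put
$$\mathrm{Vol}(\mathcal L)=v_3\,\|M\setminus\mathcal L\|.$$
Here ‖·‖ is the simplicial volume of the compact core relative to its boundary, and $v_3$ is the volume of the regular ideal tetrahedron. By Gromov and Thurston, Vol is the hyperbolic volume when the complement is hyperbolic. By Foulon and Hasselblatt, this is the case for a filling geodesic.

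For Γ = PSL₂(ℤ), M is the trefoil complement and 𝓛 is called a *modular link*. Ghys proved that 𝓛 is isotopic in M to the link with the same cyclic words in L and R on a fixed Lorenz template. The total number t of syllables $L^aR^b$ is the *trip number*. By Franks and Williams, it is the braid index of the Lorenz link.

**Problem.** What is the true order of growth of Vol, in terms of braid index and in terms of length?

### Previous results

These are the best results I know. They are quoted from memory.

* **Braid index.** Birman and Kofman [1] bounded the volume of a Lorenz link in terms of the number of strands of its T-braid, which can far exceed t. Champanerkar, Futer, Kofman, Neumann and Purcell made that bound explicit. Hui and Rodríguez-Migueles [2] proved Vol = O(t²) for modular links. Rodríguez-Migueles found families with volume comparable to t.
* **Length.** Bergeron, Pinsky and Silberman [3] proved Vol = O(ℓ) for hyperbolic surfaces and the modular surface. Rodríguez-Migueles [4] constructed geodesics with Vol ≫ ℓ/log ℓ. For random geodesics, Cremaschi, Krifka, Martínez-Granado and Vargas Pallete [5] proved a sublinear lower bound.
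* **Experiments.** Brandts, Pinsky and Silberman observed linear growth in ℓ numerically for the links of real quadratic fields.

### New results

**Theorem 1.** There are constants c, C > 0 with the following properties. Every modular link of trip number t ≥ 2 has Vol ≤ C t log t. For every large t, some modular knot of trip number t has Vol ≥ c t log t.

**Theorem 2.** For every lattice Γ there is c > 0 such that, among primitive closed orbits γ of length at most T, the proportion satisfying Vol(γ) ≥ c ℓ(γ) tends to 1 as T → ∞.

Together with [3], this shows that **the volume of a typical closed geodesic is comparable to its length**. Theorem 2 follows from an inequality valid for every link.

**Theorem 3.** For every lattice Γ there are c, C > 0 such that, for all 𝓛 and all r > 0,
$$\mathrm{Vol}(\mathcal L)\ \ge\ c\,\frac{m(N_r(\mathcal L))^3}{r^2}-C .$$

**Corollary 4.** Let $\mathcal L_d$ be the modular link formed by all closed orbits of fundamental discriminant d > 0. For every ε > 0 and all large d, $\mathrm{Vol}(\mathcal L_d)\ge \ell(\mathcal L_d)^{1-\varepsilon}$.

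### Method

The key idea of [1] is to uncoil the template, so that long stretches of orbit become twists, and hence Dehn surgeries. In §2 I push this until only two permutations remain. The volume is then at most the cost of sorting them.

Showing that this cost cannot be avoided needs a new tool, the bounded cocycle of §3. It does not depend on the template, so it works for every Γ.

Bounding simplicial volume by cocycles is Gromov's method. Empty rectangles in an orbit space come from the Agol–Guéritaud construction of veering triangulations. The bit-reversal example in §4 is borrowed from Wilber's lower bound for binary search trees.

## 2. The upper bound in Theorem 1

**Uncoiling.** Cut the template as in [1, Lemma 1]. It becomes two annuli, the *ears*, and two bands. Each band leaves the outer boundary of one ear, carries t parallel strands, and lands on a radial segment of the other ear.

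Give an ear A coordinates ρ ≤ 0 and θ ∈ ℝ/ℤ. Choose them so that the outer boundary is ρ = 0, the landing segment is θ = 0, and the orbits are the spirals ρ − θ = const. The strands land at $\rho_1<\dots<\rho_t$. Strand i makes $-\rho_i=k_i+\theta_i$ turns before leaving, where $k_i\in\mathbb Z$ and the $\theta_i\in(0,1)$ are distinct.

Take a collar A × [0,1] on the side from which the band lands. The isotopy (ρ,θ) ↦ (ρ, θ − sρ), 0 ≤ s ≤ 1, straightens the spirals. After it, strand i descends through the collar in the cylinder ρ = ρᵢ, making $k_i+\theta_i$ turns, and then runs radially to the exit. Put the $k_i$ full turns in the upper half of the collar.

**Drilling.** In one level of the upper half, take t + 1 concentric circles interleaving the strands. A full turn of strand i is the product of opposite Dehn twists about its two neighbouring circles. Regluing a level by a Dehn twist is a Dehn surgery on the twisting curve.

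Do this at both ears. Then M∖𝓛 is a Dehn filling of $M\setminus(\mathcal L_0\cup\mathcal C)$, where $\mathcal L_0$ has all $k_i=0$ and 𝒞 consists of the 2t + 2 circles. Dehn filling does not increase simplicial volume (Thurston), so it suffices to bound the drilled manifold.

**Sorting.** In each collar there remains the motion of t points
$$(\rho_i,0)\to(\rho_i,\theta_i)\to(0,\theta_i).$$
It gives the same braid as $(\rho_i\cos\phi,\theta_i\sin\phi)$, 0 ≤ φ ≤ π/2. Project this onto the rotating direction (cos φ, sin φ). Each pair of strands crosses at most once, and all crossings have the same sign. So it is a permutation braid, and such a braid is determined by its permutation and its sign.

Thus $\mathcal L_0$ consists of t parallel strands on a fixed ribbon, with two permutation braids inserted. The circles lie on two fixed annuli, each meeting the ribbon in an arc.

Label the strands of a permutation braid by their final positions, written with k = ⌈log₂ t⌉ binary digits. At stage j, order the strands by their first j digits, breaking ties by the initial order. Between stages j − 1 and j, strands with the same j-th digit do not cross. Let those with digit 1 pass in front of those with digit 0, or behind them for the opposite sign.

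Each pair then crosses at most once, always with the same sign, so these k steps compose to the given braid. Each step lies on a *pillow*: a front sheet and a back sheet sharing their top and bottom edges.

**Counting.** The link $\mathcal L_0\cup\mathcal C$ now lies on a 2-complex made of the ribbon, 2k pillows and two annuli. By stacking copies of one triangulated cube containing a pillow, triangulate the trefoil exterior with O(k) tetrahedra so that this is a subcomplex. The link meets each triangle in O(t) disjoint arcs and each edge in O(t) points.

Subdivide each triangle into O(t) triangles along these arcs, and cone each tetrahedron from its centre. The link now lies in the 1-skeleton of a triangulation with O(tk) tetrahedra. After two barycentric subdivisions, its exterior is triangulated with O(tk) tetrahedra. Hence Vol = O(t log t). ∎

Filling in the trefoil gives the same upper bound for Lorenz links in S³. By [1], it therefore holds for all T-links of braid index t.

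## 3. A bounded cocycle

### 3.1 Coordinates

Identify ℝP¹ with ℝ/πℤ by the tangent function. The universal cover $\tilde G$ acts on ℝ by increasing homeomorphisms. It acts simply transitively on
$$\mathcal T=\{(x,y,z):x<y<z<x+\pi\}.$$
Using the base point (−π/2, −π/4, 0), identify 𝒯 with $\tilde G$, the universal cover of M. The flow lines are the fibres of the map (x,y,z) ↦ (x,z) onto the strip
$$\mathcal O=\{(x,z):x<z<x+\pi\}.$$
This strip has the invariant area form $dx\,dz/\sin^2(z-x)$.

We picture a point (x,y,z) of 𝒯 as the **vertical segment** {x} × [y,z] in 𝒪, with *top* (x,z). The lifts of 𝓛 form a closed discrete set Λ ⊂ 𝒪 of *punctures*. An axis-parallel rectangle is *free* if it lies in 𝒪∖Λ.

A *chart* is a $\tilde G$-translate of the coordinates (ξ,ζ) = (−cot x, tan z), defined for −π < x < 0 and |z| < π/2. In a chart, 𝒪 is given by 1 + ξζ > 0. Each segment has its *own chart*, in which it is {0} × [−1,0].

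Suppose a segment is {ξ} × [α,β] in some chart, and put h = β − α. The transition to its own chart is
$$(\xi',\zeta)\mapsto\left(\frac{h(\xi'-\xi)}{(1+\xi'\beta)(1+\xi\alpha)},\ \frac{(\zeta-\beta)(1+\xi\alpha)}{h(1+\xi\zeta)}\right).\tag{1}$$
The usual Möbius-invariant measure on triples is a Haar measure, and in a chart it reads
$$d\mu=\frac{d\xi\,d\alpha\,d\beta}{(1+\xi\alpha)(1+\xi\beta)\,h}.\tag{2}$$
We use μ on M and on all covers.

Fix 0 < δ ≤ 1/20. The *window* of a segment is the set {|ξ| < δ, |ζ| < 1} in its own chart. The segment is **δ-surrounded** if each of the four open quadrants of its window contains a puncture. Such segments define an open set $S_\delta\subset M$. Put X = M∖𝓛.

**Proposition 5.** We have $\mu(S_\delta)\le 960\,\delta\,(5\|X\|+C_\Gamma)$, where $C_\Gamma$ depends only on Γ.

The rest of §3 proves this.

### 3.2 Four colours

Call a segment *generic* if Λ misses the vertical line containing it and the horizontal lines through its ends. Almost every segment is generic. By inner regularity, it suffices to bound μ(Q) for a compact set $Q\subset S_\delta$ of generic segments. Note that Q ⊂ X.

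Let P be the universal cover of 𝒪∖Λ, which is a plane. A point τ of the universal cover $\tilde X$ is a segment together with a lift p(τ) ∈ P of its top. Let I(τ) be the lift of the segment going down from p(τ), stopped short of the first puncture if it meets one.

Let $\tilde Q$ be the preimage of Q in $\tilde X$. For $\sigma\in\tilde Q$, let $V_\sigma$ be the lifted vertical line containing I(σ). Let $H^+_\sigma$ and $H^-_\sigma$ be the lifted horizontal lines through its top and bottom.

Each of these lines is properly embedded, projects injectively to 𝒪, and separates P into two connected sides. Two horizontal lines are equal or disjoint. We also have:

**(R)** If two such vertical lines both meet two such horizontal lines, then the rectangle they span in 𝒪 is free.

Indeed, the boundary of the rectangle lifts to a closed loop. So it has winding number zero about every puncture.

Let $U_\sigma$ be the open upper side of $H^+_\sigma$, and let $D_\sigma$ be the open lower side of $H^-_\sigma$. Colour each $\tau\in\tilde X$ as follows.

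1. $p(\tau)\in U_\sigma$, and p(τ) is strictly left of $V_\sigma$.
2. $p(\tau)\in U_\sigma$, and p(τ) is not strictly left of $V_\sigma$.
3. $p(\tau)\notin U_\sigma$, and I(τ) misses $D_\sigma$.
4. $p(\tau)\notin U_\sigma$, and I(τ) meets $D_\sigma$.

Let $e_\sigma(\tau_1,\dots,\tau_4)$ be the sign of the permutation formed by the four colours if they are distinct, and 0 otherwise. This is a cocycle: its coboundary is an alternating function of five colours, two of which must agree. Define
$$\Phi(\tau_1,\dots,\tau_4)=\int_{\tilde Q}e_\sigma(\tau_1,\dots,\tau_4)\,d\mu(\sigma).$$

### 3.3 The cocycle is bounded

Fix $\tau_1,\dots,\tau_4$. Let E be the Borel set of $\sigma\in\tilde Q$ that give $\tau_i$ colour i for every i. Discard the null set of σ for which some $p(\tau_i)$ lies on one of the three lines.

**Lemma 6.** Let σ, σ′ ∈ E have coordinates (x,y,z) and (x′,y′,z′).

(a) $V_\sigma$ meets $H^+_{\sigma'}$, and y < z′.

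(b) If y′ ≤ y, then $V_{\sigma'}$ meets $H^-_\sigma$.

(c) If the coordinates agree, then σ = σ′.

*Proof.* Put $p_i=p(\tau_i)$ for i ≤ 3. A downward vertical path cannot leave $D_\sigma$ or $D_{\sigma'}$. So some point $p_4\in I(\tau_4)$ lies in both.

(a) The sides $U_\sigma$ and $U_{\sigma'}$ both contain $p_1$, and their closures both omit $p_3$. Hence they are nested. Assume $U_{\sigma'}\subset U_\sigma$. We prove (a) for both orders of the pair.

The line $V_\sigma$ separates $p_1$ from $p_2$, so it meets the connected set $U_{\sigma'}$. It also leaves $U_\sigma$. Hence it crosses $H^+_{\sigma'}$, at height z′ ≥ z > y.

The line $H^-_{\sigma'}$ separates $p_3$ from $p_4$, which both lie below $H^+_\sigma$. So this line lies below $H^+_\sigma$. Thus I(σ′) starts in $\overline{U_\sigma}$ and ends outside it. It therefore meets $H^+_\sigma$, at height z > y′.

(b) The sides $D_\sigma$ and $D_{\sigma'}$ contain $p_4$ and their closures omit $p_3$, so they too are nested. By (a), $V_\sigma$ meets $H^+_{\sigma'}$ above height y. So $H^+_{\sigma'}$ lies outside $\overline{D_\sigma}$.

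If $D_{\sigma'}\subset D_\sigma$, it follows that I(σ′) meets $H^-_\sigma$. Then y′ ≤ y, with equality only if the two sides coincide. By symmetry, $D_\sigma\subsetneq D_{\sigma'}$ would force y < y′. This proves (b).

(c) The line $V_\sigma$ meets $H^+_\sigma$ and $H^+_{\sigma'}$ at the same height, so these lines coincide. The two tops lie on this line and have the same abscissa, so they coincide too. ∎

**Lemma 7.** μ(E) ≤ 40δ.

*Proof.* By inner regularity we may replace E by a nonempty compact subset. By Lemma 6(c) we may measure it in 𝒯.

Choose $\sigma_0\in E$ with least y, and let $x_0$ be its abscissa. Let $z_0$ be the least z on E. Take a chart with origin $(x_0,z_0)$. By Lemma 6(a) and (b), every σ ∈ E appears in this chart as {ξ} × [α,β] with α < 0 ≤ β. In particular |α|, β ≤ h.

By Lemma 6 and (R), the rectangle with abscissae between 0 and ξ and heights [α,β] is free. Both lower quadrants of the window of σ contain punctures. So (1) gives h|ξ| < δ(1 + ξα), whence
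$$|\xi|<2\delta/h.\tag{3}$$
The density (2) is therefore at most 2/h on E.

Substitute ξ′ = ξ ± 2δ/h and ζ = β + 2h in (1). The resulting coordinates have absolute values at least
$$\frac{2\delta}{(1+4\delta)(1+2\delta)}>\delta\qquad\text{and}\qquad\frac{2(1-2\delta)}{1+6\delta}>1.$$
So the window of σ lies in {|ξ′| < 4δ/h, ζ < 3h}.

Let Ξ = max |ξ| and Z = max β over E, attained at $\sigma_1$ and $\sigma_2$ respectively. If either is zero, E is null, so assume both are positive.

By Lemma 6(a) and (R), the lines $V_\sigma,V_{\sigma_1},H^+_\sigma,H^+_{\sigma_2}$ span a free rectangle. If 4δ/Ξ < h < Z/3, this rectangle contains an upper quadrant of the window of σ, which is impossible. So every σ ∈ E has h ≤ 4δ/Ξ or h ≥ Z/3.

Integrate in the variables (ξ,β,h), using (3) in the second range:
$$\mu(E)\le\int_0^{4\delta/\Xi}2\Xi\cdot h\cdot\frac2h\,dh+\int_{Z/3}^\infty\frac{4\delta}{h}\cdot Z\cdot\frac2h\,dh=16\delta+24\delta.\qquad∎$$

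There are 24 orders of the colours, so Φ is well defined and
$$\|\Phi\|_\infty\le960\,\delta .$$
It is invariant under deck transformations. Evaluating it on the vertices of lifted simplices makes it a bounded singular 3-cocycle on X.

### 3.4 The cocycle is local

By compactness of Q there is κ > 0 with the following property. If (x,y,z) represents a point of Q, then every rectangle J × [y,z] ⊂ 𝒪 with x ∈ J and area less than κ is free.

Let $K\subset\tilde X$ be compact and path connected. Its *hull* is the box x(K) × y(K) × z(K). Call K *narrow* if the rectangle x(K) × [min y(K), max z(K)] lies in 𝒪 and is either free or of area less than κ.

**Lemma 8.** Suppose K is narrow and contains all four colours for some $\sigma\in\tilde Q$. Then the coordinates (x,y,z) of σ lie in the hull of K. Moreover, x(K) × [y,z] is free, and its lift through σ contains the top of every point of K of colour 3.

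*Proof.* The connected set p(K) meets $V_\sigma$ and $H^+_\sigma$. So x ∈ x(K) and z ∈ z(K).

Take τ ∈ K of colour 4. Either I(τ) or p(K) meets $H^-_\sigma$. In both cases min y(K) ≤ y. By narrowness, x(K) × [y,z] is free. Widen this rectangle slightly, keeping it free, and let R be its lift through σ.

Now take τ ∈ K of colour 3. Follow a path in p(K) from p(τ) until it first meets $H^+_\sigma\cup H^-_\sigma$. Its endpoint has abscissa in x(K), so it lies in R. The path stays between the two lines and cannot cross the vertical sides of R. Hence p(τ) ∈ R.

Since I(τ) misses $D_\sigma$, we get y(τ) ≥ y. Thus y ∈ y(K). ∎

### 3.5 Evaluation on the fundamental class

**The boundary.** We choose a compact core $\bar X\subset X$ with Q in its interior, and a real fundamental cycle w of $\partial\bar X$. They will satisfy $|w|_1\le C_\Gamma$ and the following condition:

**(∗)** No lifted simplex of w contains all four colours for any $\sigma\in\tilde Q$.

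Tori have fundamental cycles of arbitrarily small norm. On the tori around 𝓛, fix such cycles of total norm at most 1, and then shrink the tori towards 𝓛. The image in 𝒯 of each lifted simplex converges to a compact piece of a flow line over a puncture. So the simplex eventually becomes narrow, with hull missing all lifts of Q.

At a cusp of M, take a cusp torus far out. It has a fundamental cycle with a bounded number of simplices, each lifting into a $\tilde G$-translate of one fixed small box in 𝒯. Far enough out, these boxes miss all lifts of Q. The rectangles in the definition of narrowness are then also free, because a puncture in one would put a point of 𝓛 within bounded distance.

In both cases Lemma 8 gives (∗).

**The interior.** Let ω be a relative fundamental cycle of $\bar X$ with ∂ω = w. We claim that
$$|\Phi(\omega)|=\mu(Q).\tag{4}$$

Iterated barycentric subdivision changes ω by a boundary plus a chain whose simplices factor through simplices of w. By (∗), it does not change Φ(ω). So, to prove (4), we may assume that all simplices are as small as we wish.

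A small lifted simplex K is narrow, and its hull lifts to a box in $\tilde X$ containing K. By Lemma 8, only σ in this lifted box contribute to Φ. For such σ = (x,y,z), the colour of a point (x′,y′,z′) of the box is given by a Euclidean rule:

* if z′ > z, the colour is 1 or 2 according as x′ < x or x′ ≥ x;
* if z′ ≤ z, the colour is 3 or 4 according as y′ ≥ y or y′ < y.

Hence $\Phi(\omega)=\int_Q n(\sigma)\,d\mu(\sigma)$. Here n(σ) counts, with signs and coefficients, the simplices of ω near σ whose vertices receive four colours under this rule.

Take a small box B around σ. The count is a cocycle on sufficiently small simplices, supported near σ, and the required smallness is uniform over the compact set Q. Small chains compute homology. So we may compute n(σ) on a fine triangulation having B as a subcomplex.

The four colour regions meet ∂B in four discs, arranged like the faces of a tetrahedron. As in Sperner's lemma, the colouring therefore defines a map (B,∂B) → (Δ³,∂Δ³) of degree ±1, and this degree is n(σ). The sign does not depend on σ, since $\tilde G$ preserves the direction of each coordinate. This proves (4).

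**Conclusion.** The stabiliser A of a component of the preimage of $\partial\bar X$ in $\tilde X$ is abelian, so it has an invariant mean. Fix $\tau_*$ in that component, and for points of that component put
$$\Psi(\tau_1,\tau_2,\tau_3)=\operatorname{mean}_{g\in A}\Phi(g\tau_*,\tau_1,\tau_2,\tau_3).$$
Doing this for each boundary torus gives a 2-cochain Ψ on $\partial\bar X$. Its coboundary is the restriction of Φ, and $\|\Psi\|_\infty\le\|\Phi\|_\infty$.

Therefore Φ(ω′) − Ψ(∂ω′) has the same value for every relative fundamental cycle ω′. Since $|\partial\omega'|_1\le4|\omega'|_1$, equation (4) gives
$$\mu(Q)\le\|\Phi\|_\infty\,(5|\omega'|_1+|w|_1).$$
Taking the infimum over ω′ proves Proposition 5. ∎

## 4. The lower bound in Theorem 1

Let $N=2^k$ be the largest power of 2 not exceeding t. For 0 ≤ i < N, let $\bar i$ be obtained by reversing the k binary digits of i. Consider the modular knot with the primitive word
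$$(LR)^{t-N}\prod_{i=0}^{N-1}L^{N+i}R^{N+\bar i}.$$
Its trip number is t.

By the continued fraction coding, for each i the geodesic has a lift with endpoints $-1/[N+\bar i;\dots]$ and $[N+i;\dots]$. So in the standard chart, each open unit square $(N+\bar i,\,N+i)+(0,1)^2$ contains a puncture.

Every rectangle in [N,2N]² with sides at least 2 and area at least 16N has a puncture in its interior. Indeed, it contains a dyadic rectangle of area greater than N. Lying in that dyadic rectangle prescribes some leading and some trailing digits of i, fewer than k in all, so some i qualifies.

Consider the segments {ξ} × [β − h, β] with
$$\xi,\beta\in[5N/4,\,7N/4],\qquad 64\le h\le N/4 .$$
The four rectangles of width 16N/h and height h with a corner at (ξ,β) lie in [N,2N]². Each has a puncture in its interior. By (1), the segment is δ-surrounded with δ = 16/N³. By (2), these segments have total measure at least
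$$\frac{(N/2)^2\log(N/256)}{16N^4}.$$

They represent distinct points of M. To see this, drop the perpendicular in the upper half-plane from −1/ξ to the geodesic with endpoints β − h and β. Its foot has imaginary part greater than 1. An element of PSL₂(ℤ) carrying one such triple to another is therefore an integer translation. Since −1/ξ ∈ (−1,0) for both triples, it is the identity.

Thus $\mu(S_\delta)/\delta\ge N\log(N/256)/1024$. Proposition 5 gives Vol ≥ c t log t for large t. ∎

These knots have length O(t log t). So they are also explicit examples attaining the linear bound of [3].

## 5. Proofs of Theorem 3 and Corollary 4

From now on t denotes time. Let $B_r$ be the closed r-ball about the identity of G.

**Proof of Theorem 3.** Put $W=N_r(\mathcal L)$ and η = m(W). For signs $\epsilon_1,\epsilon_2$, let
$$Y=\begin{pmatrix}0&\epsilon_2\\-\epsilon_1&0\end{pmatrix}.$$
For $b\in B_r$, the orbit through $v\exp(sY)b$ has coordinates $(\epsilon_1s,\epsilon_2s)+O(s^2+r)$ in the own chart of v. So there are constants A and $s_0$ with the following property. If $Ar\le s\le s_0$ and $v\exp(sY)\in W$, then the $(\epsilon_1,\epsilon_2)$ quadrant of the square |ξ|, |ζ| < 2s contains a puncture.

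Let k = ⌈8/η⌉ and ρ = 2kAr ≤ 18Ar/η. If ρ > min(s₀, 1/5), then η³/r² is bounded, and the theorem holds by the choice of C. So assume ρ ≤ min(s₀, 1/5).

Put g = exp(ArY), and let F be the set of v ∈ W such that $vg^j\notin W$ for all 1 ≤ j ≤ k. The sets $F,Fg,\dots,Fg^k$ are disjoint, so m(F) ≤ η/8.

Remove F from W for each of the four choices of signs. What remains has measure at least η/2. Each of its points has punctures in all four quadrants of the square |ξ|, |ζ| < ρ.

Flowing for time log ρ preserves m and turns this square into the window with δ = ρ². Hence $m(S_{\rho^2})\ge\eta/2$, and Proposition 5 gives the theorem. ∎

**Proof of Corollary 4.** Let $\nu_d$ be normalised length measure on $\mathcal L_d$, and put $r=d^{-1/4}$. We use two published results.

* By Duke's equidistribution theorem, there is a compact Ω with $\nu_d(\Omega)\ge1/2$ for all large d.
* Linnik's basic lemma, as proved by Einsiedler, Lindenstrauss, Michel and Venkatesh [6], gives
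$$(\nu_d\times\nu_d)\{(v,v')\in\Omega^2:\operatorname{dist}(v,v')\le r\}\ll_{\Omega,\varepsilon} r^3d^{\varepsilon}.$$

The function $f(v)=\nu_d(\Omega\cap vB_{r/2})$ vanishes outside $N_r(\mathcal L_d)$. It satisfies $\int f\,dm\gg r^3$ and $\int f^2\,dm\ll r^6d^\varepsilon$. By Cauchy–Schwarz, $m(N_r(\mathcal L_d))\gg d^{-\varepsilon}$.

Theorem 3 now gives $\mathrm{Vol}(\mathcal L_d)\gg d^{1/2-3\varepsilon}$ for small ε and large d. The class number formula gives $\ell(\mathcal L_d)\ll d^{1/2}\log d$. Since ε is arbitrary, the corollary follows. ∎

## 6. Proof of Theorem 2

We use three classical facts about lattices in G.

* The geodesic flow is mixing.
* The number of primitive closed orbits of length at most T is asymptotic to $e^T/T$ (Huber, Selberg).
* The sum of their length measures, divided by $e^T$, converges to m on compactly supported continuous functions (Bowen, Margulis; see [7] for finite area).

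Let $u_s$ and $\bar u_s$ be the lower and upper unipotent matrices. They satisfy $u_sa_t=a_tu_{e^ts}$ and $\bar u_sa_t=a_t\bar u_{e^{-t}s}$. Put $r=T^{-1/2}$.

**Lemma 9.** There is η > 0 such that the set
$$\mathcal B_T=\{v:\ m(N_{3r}(va_{[0,T/2]}))<\eta\}$$
satisfies $m(\mathcal B_T)\to0$ as T → ∞.

*Proof.* Fix a compact Ω with m(Ω) > 0.99. Choose n ∼ (log T)² with $e^n$ an integer, and put J = ⌊T/(2n)⌋. For 1 ≤ j < J, *block j* is the time interval [jn,(j+1)n]. Its *past* is $P_j(v)=va_{[0,(j-1)n]}$. Below, "almost surely" means with m-probability tending to 1 as T → ∞.

*Step 1: new times.* Call t ∈ [0,T/2] *new* if $va_t\in\Omega$ and $\operatorname{dist}(va_t,va_s)>r$ for all 0 ≤ s ≤ t − 1.

For new t, the ball of radius r/2 about $va_t$ has measure ≫ r³. The new times whose balls contain a given point lie in an interval of length 1, so they have measure O(r). Consequently, if the new times have measure at least T/4, then
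$$m(N_r(va_{[0,T/2]}))\ge c_0Tr^2=c_0,$$
where $c_0>0$ depends only on Ω. We will take $\eta\le c_0$.

*Step 2: short returns.* Let R be the set of v with $\operatorname{dist}(v,va_{-t})\le r$ for some t ∈ [1,2n].

We use the closing lemma in G. For |t| ≥ 1 and $b\in B_r$, it gives $a_tb=h^{-1}a_lh$ with l = t + O(r) and $h\in B_{O(r)}$. So each v ∈ R has the form wh, where w has period |l| ≤ 2n + 1 and both h and $a_{-l}ha_l$ lie in $B_{O(r)}$.

For a given closed orbit and period, such points have measure $O(|l|r^2e^{-|l|})$. Summing over orbits and periods gives m(R) = O(n²r²), which tends to 0. By Markov's inequality, the orbit almost surely spends time less than T/100 in R.

*Step 3: leaving Ω.* By mixing and Chebyshev's inequality, almost surely the orbit spends time less than T/100 outside Ω, and at most J/50 of the points $va_{jn}$ lie outside Ω.

*Step 4: long returns.* Call block j *stale* if the orbit spends more than n/10 of it in $N_r(P_j(v))$. Let $A_j$ be the event that block j is stale, $va_{jn}\in\Omega$, and $m(N_{3r}(P_j(v)))<\eta$. We claim that, for small η, almost surely at most J/10 of the events $A_j$ occur.

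Write $v=wu_s$, where w has law m and s is independent and uniform in [0,1]. Then v has law m. Put
$$s_j=e^{-jn}\lfloor e^{jn}s\rfloor,\qquad v_j=wu_{s_j}.$$
Let $\mathcal F_j$ be the σ-algebra generated by $(w,s_j)$. These σ-algebras increase with j. Up to time (j−1)n, the orbits of v and $v_j$ stay within $O(e^{-n})=o(r)$ of each other.

Hence $A_j$ is contained in the $\mathcal F_{j+2}$-measurable event $A'_j$ defined by three conditions:

* $W_j=N_{2r}(P_j(v_j))$ has measure less than η;
* $v_ja_{jn}\in\Omega u_{[-1,0]}$;
* the orbit of $v_{j+2}$ spends more than n/10 of block j in $N_{3r/2}(P_j(v_j))$.

The first two conditions are $\mathcal F_j$-measurable. Condition on $\mathcal F_j$ and suppose they hold. Then $va_{jn}=v_ja_{jn}u_{s'}$ with s′ uniform in [0,1]. Take further independent uniform α, β ∈ [0,1]. The law of
$$q=v_ja_{jn}u_{s'}\bar u_\alpha a_\beta$$
is at most $C_\Omega\, m$.

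After time log T, the orbit of q follows that of $va_{jn+\beta}$ within o(r). So on $A'_j$ it spends at least n/20 of the time interval [0,n] in $W_j$. By invariance of m and Markov's inequality, the points with this property have measure at most 20η. Thus, for small η,
$$\Pr(A'_j\mid\mathcal F_j)\le20C_\Omega\eta\le1/20 .$$

The bounded variables $1_{A'_j}-\Pr(A'_j\mid\mathcal F_j)$ have mean zero, and they are uncorrelated when their indices differ by at least 2. By Chebyshev's inequality, their sum is almost surely at most J/20. This proves the claim.

*Step 5: conclusion.* Suppose $v\in\mathcal B_T$ satisfies the conclusions of Steps 2–4. Then at most 0.12J blocks are stale.

If a time t in block j is not new, then $va_t$ lies outside Ω, or in R, or in $N_r(P_j(v))$. So the times that are not new have measure at most
$$(0.12+0.1)\,T/2+T/50+2n<T/4 .$$
Step 1 now contradicts $v\in\mathcal B_T$. Hence $m(\mathcal B_T)\to0$. ∎

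**Passing to closed orbits.** Call a primitive closed orbit γ of length at most T *bad* if $m(N_{4r}(\gamma))<\eta/2$. If γ is not bad and T is large, Theorem 3 gives Vol(γ) ≥ cT ≥ cℓ(γ). It remains to show that there are $o(e^T/T)$ bad orbits.

Fix any compact Ω′ ⊂ M, and take ε > 0 small compared with the injectivity radius on Ω′. Put
$$D=\{u_s\bar u_\alpha:\ |s|\le\varepsilon e^{-T},\ |\alpha|\le\varepsilon\}.$$

Let v lie on a bad orbit γ. Every orbit starting in vD stays within r of γ during [log T, T/2]. The 3r-neighbourhood of its earlier part has measure O(r² log T) = o(1). So $vD\subset\mathcal B_T$ for large T.

Now let v range over the points of Ω′ on bad orbits whose lengths lie in one interval of length ε. We check that the map (v,g) ↦ vg, with g ∈ D, is injective.

Suppose vg = v′g′, and choose lifts to G for which this equality holds. Let $\gamma_1,\gamma_2\in\Gamma$ satisfy $\gamma_1v=va_l$ and $\gamma_2v'=v'a_{l'}$, where l and l′ are the two lengths. The lifted orbits stay O(ε) apart up to time T, so $\operatorname{dist}(\gamma_1v,\gamma_2v)=O(\varepsilon)$. Hence $\gamma_1=\gamma_2$, and v and v′ lie on one flow line in G. Uniqueness of the coordinates $a_tu_s\bar u_\alpha$ then gives v = v′ and g = g′.

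The Jacobian of these coordinates is bounded below. So the total length of these bad orbits inside Ω′ is
$$O_{\Omega'}\big(e^T\,m(\mathcal B_T)\big)=o(e^T).$$
For fixed K, finitely many such intervals cover [T − K, T].

The orbits shorter than T − K have total length $O(e^{T-K})$. By the counting and equidistribution theorems, the total length outside Ω′ is eventually an arbitrarily small multiple of $e^T$, once Ω′ is large enough. The constant η depends on neither K nor Ω′. So the bad orbits have total length $o(e^T)$.

Only $O(e^{T/2})$ orbits are shorter than T/2. Hence the number of bad orbits is $o(e^T/T)$, which proves Theorem 2. ∎

## 7. Scope

Theorems 1 and 2 give sharp orders of growth, but not asymptotic constants. Corollary 4 falls short of the experimentally observed linear growth by an ε in the exponent. In the modular case, the lower bounds concern complements in M, so the trefoil is removed as well as the link.
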